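\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\im}{im}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\title{The additive structure of the dual Steenrod algebra of a finite $p$-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite $p$-group $G$, we split the $G$-equivariant mod $p$ dual Steenrod algebra into explicit finite complexes, with multiplicities that do not depend on $G$. If $G$ contains $C_p\times C_p$, we show that its indecomposable summands have unbounded size.
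\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, and let $\HH$ be the Eilenberg--MacLane $G$-spectrum of the constant Mackey functor $\ul{\FF}_p$. The equivariant dual Steenrod algebra is the $\HH$-module $\HH\wedge\HH$. Write $\GL_n=\GL_n(\FF_p)$, and let $\epsilon_n$ be the Steinberg idempotent. Extending work of Mitchell and Priddy \cite{MP}, Sankar expressed $\HH\wedge\HH$ in terms of equivariant classifying spaces \cite[Thm.~2]{Sankar}:

\begin{thm}[Sankar]\label{thm:Sankar}
If $G$ is a $p$-group, then as $\HH$-modules
$$ \HH\wedge\HH\simeq\bigvee_{n\ge0}\Sigma^n\HH\wedge\epsilon_nB_G(\ZZ/p)^n_+. $$
\end{thm}

The terms with $n\ge1$ are infinite complexes, and it remains to evaluate them. The module $\HH\wedge\HH$ is known for $G=C_2$, where it is free \cite{HuKriz}, and for $G=C_p$, where two-cell complexes also appear \cite{SW,HKSZ}. For cyclic $p$-groups and dihedral $2$-groups, the Thom spectrum theorems of \cite{BW,HW,Levy} identify it with the homology of a loop space. There is also a spectral sequence for cyclic $2$-groups \cite{HH}, and a computation of the integer-graded Steenrod algebra for cyclic $p$-groups \cite{Pan}. In general, even the homology of $B_G\Sigma_p$, which is the term $n=1$, is described in \cite{BWZZ} as largely unsolved.

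We evaluate all of the terms, for all $p$-groups. Let $\rho$ be the regular representation of $G$, taken over $\mathbb R$ if $p=2$ and over $\mathbb C$ if $p$ is odd. Let
$$ Z=S(\rho)/\mu_p $$
be its projective space or lens space, a closed $G$-manifold. In Section~\ref{sec:B} we construct a splitting
$$ \HH\wedge Z^n_+\simeq\bigvee_\lambda\bZ_\lambda^{\vee\dim\lambda}, $$
where $\lambda$ runs over the simple $\FF_p[\GL_n]$-modules and $\bZ_\lambda$ is the telescope of an explicit self-map. Let $m(\lambda,d)$ be the multiplicity of the Steinberg module in $\Gamma^d(\FF_p^n)\otimes\lambda$, where $\Gamma^d$ is the divided power. These integers do not involve $G$, and Proposition~\ref{prop:mult} gives their generating function.

\begin{thm}\label{thm:main}
For every finite $p$-group $G$ there is an equivalence of $\HH$-modules
$$ \HH\wedge\HH\simeq\bigvee_{n\ge0}\ \bigvee_{d\ge0}\ \bigvee_{\lambda}\big(\Sigma^{n+d\rho}\bZ_\lambda\big)^{\vee m(\lambda,d)}, $$
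where $\lambda$ runs over the simple $\FF_p[\GL_n]$-modules.
\end{thm}

\begin{cor}\label{cor:main}
For every finite group $G$, the module $\HH\wedge\HH$ is a wedge of compact $\HH$-modules. If $G$ is a $p$-group, its indecomposable summands are, up to suspension by representations, exactly those of the modules $\HH\wedge Z^n_+$, $n\ge0$.
\end{cor}

For $G=C_p$, finitely many building blocks suffice. In general an infinite family is needed.

\begin{thm}\label{thm:large}
Suppose that the finite group $G$ contains $C_p\times C_p$. Then $\HH\wedge\HH$ is not a wedge of retracts of modules with a bounded number of cells. In particular, it is not a wedge of $RO(G)$-graded suspensions of finitely many compact modules.
\end{thm}

(A cell is a module $\HH\wedge G_+\wedge_KS^W$, with $W$ a virtual representation of a subgroup $K$.)

These results are additive: we do not determine the product or the coproduct. The modules $\bZ_\lambda$ may decompose further, and we obtain multiplicities only for $p$-groups.

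\subsection*{Conventions}
The group $G$ is a $p$-group unless we say otherwise. All $G$-spectra are genuine, maps of $\HH$-modules are taken up to homotopy, and $X^{\Phi K}$ denotes geometric fixed points. We write $H=H\FF_p$, and $H_*$, $H^*$ for ordinary mod $p$ homology and cohomology. We put $\KK=\mathbb R$ if $p=2$ and $\KK=\mathbb C$ otherwise, so that $\mu_p\subset\KK^\times$ and $\rho=\KK[G]$. We put $c=\dim_{\mathbb R}\KK$. When a subgroup $K\le G$ is under discussion, $q$ is its index, a power of $p$.

\section{Equivariant preliminaries}

\subsection*{Modular fixed points}

Let $K\le G$. Transfers from proper subgroups vanish in $\ul\FF_p$, so $\HH^{\Phi K}$ is a connective commutative ring spectrum with $\pi_0=\FF_p$. Truncation gives a ring map $\HH^{\Phi K}\to H$. For an $\HH$-module $M$, set
$$ \Psi^K(M):=\pi_*\big(H\wedge_{\HH^{\Phi K}}M^{\Phi K}\big). $$
This functor takes cofiber sequences to long exact sequences, commutes with wedges and telescopes, and satisfies
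$$ \Psi^K(\HH\wedge X)=H_*(X^{\Phi K}). $$
It is the homology of the modular fixed points of Balmer and Gallauer \cite{BG}; see also \cite{Fuhrmann}. The next lemma is an easy case of their conservativity theorem. Behrens and Wilson use the same test for $C_2$ \cite[Lem.~2.8]{BW}.

\begin{lem}\label{lem:detect}
A map of bounded below $\HH$-modules is an equivalence if it induces an isomorphism on $\Psi^K$ for all $K\le G$.
\end{lem}

\begin{proof}
Let $C$ be the cofiber. If $C^{\Phi K}$ were nonzero, its lowest homotopy group would survive to $\Psi^K(C)=0$. So all geometric fixed points of $C$ vanish.
\end{proof}

\subsection*{Norms}

Let $X$ be a $G$-space and $W$ a representation. A class $b\in\HH^W(X)$ defines a cap product
$$ b\cap-:\HH\wedge X_+\to\Sigma^W\HH\wedge X_+. $$
On $\Psi^K$ this map induces the cap product with the class
$$ \Psi^K(b):X^K_+\to\Sigma^{W^K}\HH^{\Phi K}\to\Sigma^{W^K}H. $$
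The spectrum $\HH$ is a commutative ring in the genuine sense \cite{Ullman}. Hence a nonequivariant class $y\in H^c(X)$ has a norm $N(y)\in\HH^\rho(X)$, the composite
$$ X_+\to\Map(G,X)_+=N_e^G(X_+)\xrightarrow{N_e^Gy}\Sigma^\rho N_e^GH\to\Sigma^\rho\HH. $$
The first map sends $x$ to the function $g\mapsto gx$. The following is a cohomological version, for all $p$-groups, of the compatibility of norms with fixed points in \cite[\S3]{BW}.

\begin{lem}\label{lem:norm}
If $y\in H^c(X)$ is $G$-invariant, then $\Psi^K(N(y))=y^q|_{X^K}$.
\end{lem}

\begin{proof}
The restriction of $N_e^G$ to $K$ is a smash product of copies of $N_e^K$, indexed by $G/K$. There is a natural monoidal equivalence $Y\simeq(N_e^KY)^{\Phi K}$ \cite[App.~B]{HHR}. For $Y=X_+$, it identifies $X$ with the constant functions in $\Map(K,X)$. Therefore
$$ \Psi^K(N(y))=\prod_{gK\in G/K}\varphi(g^*y)|_{X^K}, $$
where $\varphi$ is the composite $H\simeq(N_e^KH)^{\Phi K}\to\HH^{\Phi K}\to H$. No signs arise, since either $p=2$ or $\rho^K=\KK^{G/K}$ has its complex orientation. The map $\varphi$ preserves the unit, so it is the identity.
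\end{proof}

\subsection*{Summands}

Call a self-map $f$ of a bounded below $\HH$-module $M$ a \emph{$\Psi$-idempotent} if every $\Psi^K(f)$ is idempotent. Write $fM$ for its telescope, so that $\Psi^K(fM)=\im\Psi^K(f)$.

\begin{lem}\label{lem:tel}
Let $f$ and $f'$ be $\Psi$-idempotents of $M$ and $M'$.
\begin{enumerate}
\item The map $M\to fM\vee(1-f)M$ is an equivalence.
\item Suppose that $h:M\to M'$ is a map such that $\Psi^K(f'h)$ carries $\im\Psi^K(f)$ isomorphically onto $\im\Psi^K(f')$ for all $K$. Then $fM\simeq f'M'$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:detect}. The resulting inclusion $fM\to M$ identifies $\Psi^K(fM)$ with $\ker\Psi^K(1-f)=\im\Psi^K(f)$. For (2), apply Lemma~\ref{lem:detect} to the composite $fM\to M\xrightarrow{h}M'\to f'M'$.
\end{proof}

For the rest of this section $G$ may be any finite group. The groups of maps between compact $\HH$-modules are finite, because this holds for suspensions of the generators $\HH\wedge G/K_+$. Idempotent self-maps split. So a compact module is a finite wedge of indecomposable modules, and these have local endomorphism rings.

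\begin{lem}\label{lem:KS}
If the $\HH$-modules $C_i$ are compact, every retract of $\bigvee C_i$ is a wedge of indecomposable summands of the $C_i$.
\end{lem}

\begin{proof}
We may assume that the $C_i$ are indecomposable. Consider $\bigoplus_i[C_i,X]$ as a module over the ring $\bigoplus_{i,j}[C_i,C_j]$, with a unit adjoined. By compactness, this functor of $X$ preserves sums and is fully faithful on retracts of wedges of the $C_i$. It takes each $C_i$ to a cyclic module with local endomorphism ring. Now apply Warfield's theorem \cite{Warfield}: a summand of a direct sum of countably generated modules with local endomorphism rings is a direct sum of copies of those modules.
\end{proof}

\section{Homology of $B_G(\ZZ/p)^n$}\label{sec:B}

\subsection*{Lens spaces}

We use the model $B=S(\rho^{\oplus\infty})/\mu_p$ for $B_G\ZZ/p$, and regard $Z$ as a subspace of $B$. Each character $\alpha:K\to\mu_p$ occurs $q$ times in $\rho$. Consequently
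\begin{equation}\label{eq:fixed}
(B^K,Z^K)=\coprod_{\alpha\in\Hom(K,\mu_p)}\big(S^\infty/\mu_p,\ S^{cq-1}/\mu_p\big),
\end{equation}
and each component of $B^K$ maps to $B$ by a nonequivariant equivalence. Let $y\in H^c(B)$ be the standard polynomial generator. It is $G$-invariant because $G$ is a $p$-group. Recall that
$$ H^*(S^{cq-1}/\mu_p)=H^*(B\mu_p)/(y^q). $$
We abbreviate $\bZ_n:=\HH\wedge Z^n_+$.

\begin{prop}\label{prop:retract}
The inclusion $\bZ_1\to\HH\wedge B_+$ has a unique retraction of $\HH$-modules.
\end{prop}

\begin{proof}
A retraction is an extension over $B_+$ of the unit map $Z_+\to\HH\wedge Z_+$. Put
$$ Y=\Sigma^{-1}(B/Z)\wedge D(Z_+), $$
where $D$ is Spanier--Whitehead duality. The obstruction to an extension lies in $\HH^0(Y)$, and two extensions differ by an element of $\HH^0(\Sigma Y)$.

By (\ref{eq:fixed}), the relative cells of $(B^K,Z^K)$ have dimension at least $cq$, while $Z^K$ has dimension $cq-1$. So $Y^{\Phi K}$ is connective for every $K$. By isotropy separation and induction on subgroups, $Y$ is connective. It follows that
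$$ \HH^0(\Sigma Y)=0\qquad\text{and}\qquad\HH^0(Y)=\Hom(\ul\pi_0Y,\ul\FF_p). $$
The restriction maps of $\ul\FF_p$ are injective, so an element of the second group is determined by its underlying class. The underlying obstruction is zero, because $H_*(Z)\to H_*(B)$ is injective.
\end{proof}

Taking smash powers over $\HH$, we obtain maps
$$ \bZ_n\xrightarrow{\ i\ }\HH\wedge B^n_+\xrightarrow{\ r\ }\bZ_n,\qquad ri=1. $$

\subsection*{The action of $\GL_n$}

Let $V=\FF_p^n$. The group $\GL_n$ acts up to $G$-homotopy on $B^n=B_GV$. For $g\in\GL_n$, define
$$ \bar g:=r\circ g\circ i:\bZ_n\to\bZ_n, $$
and extend this notation linearly to $\FF_p[\GL_n]$ and to matrices over it.

Let $y_1,\dots,y_n\in H^c(B^n)$ be the pullbacks of $y$. They span a copy of $V^*$. Let $S=\bigoplus_dS^d$ be the polynomial algebra on them, graded by polynomial degree, so that $\Gamma^d:=\Gamma^d(V)$ is dual to $S^d$. Set $b_j=N(y_j)\in\HH^\rho(B^n)$. Euler classes of this kind also appear in \cite{HuKriz,BWZZ}.

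For $I\in\mathbb N^n$ we have a map
$$ r\circ(b^I\cap-):\HH\wedge B^n_+\to\Sigma^{|I|\rho}\bZ_n. $$
The connectivity of the targets tends to infinity, so their product is their wedge. Using the basis of $\Gamma^d$ dual to the monomials $y^I$, we assemble these maps into
$$ \Theta:\HH\wedge B^n_+\to\bigvee_{d\ge0}M_d,\qquad M_d:=\Gamma^d\otimes\Sigma^{d\rho}\bZ_n. $$

The norm is not additive, so $\GL_n$ need not preserve the span of the $b_j$. However, $\Psi^K$ turns the norm into a power of the Frobenius, which is additive. This is enough to control the action.

\begin{prop}\label{prop:theta}
The map $\Theta$ is an equivalence. For every $K\le G$:
\begin{enumerate}
\item the maps $\Psi^K(\bar g)$ define an action of $\GL_n$ on $\Psi^K(\bZ_n)$;
\item the map $\Psi^K(\Theta g\Theta^{-1})$ preserves the filtration by the subspaces $\bigoplus_{d'\le d}\Psi^K(M_{d'})$, and acts on the $d$th quotient as $\Psi^K(g\otimes\bar g)$.
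\end{enumerate}
\end{prop}

\begin{proof}
All the graded vector spaces involved have finite type, so we may dualize. The dual of $\Psi^K(\HH\wedge B^n_+)$ is $A=H^*((B^n)^K)$. By (\ref{eq:fixed}), $A$ is a finite product of copies of $H^*(BV)$. In particular it is free over $\FF_p[y_1^q,\dots,y_n^q]$. Let $J\subset A$ be the ideal generated by the $y_j^q$. Then $i^*$ identifies $A/J$ with $H^*((Z^n)^K)$, and $r^*$ is a linear section of $A\to A/J$.

By Lemma~\ref{lem:norm}, the dual of $\Psi^K(\Theta)$ is
$$ \bigoplus_dS^d\otimes A/J\to A,\qquad y^I\otimes z\mapsto y^{qI}\,r^*(z). $$
Freeness shows that this map is an isomorphism, and that it carries the sum of the terms of degree at least $d$ onto $J^d$. Hence $\Theta$ is an equivalence, by Lemma~\ref{lem:detect}.

The map $S\to A$ given by $s\mapsto s^q|_{(B^n)^K}$ is an $\FF_p$-algebra homomorphism, and it is $\GL_n$-equivariant. So $J$ is stable under $\GL_n$. The induced action of $g$ on $A/J$ is $i^*g^*r^*=\bar g^*$, which proves (1). Moreover the isomorphism
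$$ S^d\otimes A/J\to J^d/J^{d+1},\qquad s\otimes z\mapsto s^qz, $$
is equivariant for the diagonal action. This is the dual of (2).
\end{proof}

\subsection*{The modules $\bZ_\lambda$}

The field $\FF_p$ is a splitting field for $\GL_n$. For each simple module $\lambda$, choose a primitive idempotent $e_\lambda\in\FF_p[\GL_n]$ with $e_\lambda\lambda\ne0$. Then $e_\lambda\lambda$ is one-dimensional, and $e_\lambda$ kills the other simple modules. By Proposition~\ref{prop:theta}(1), $\bar e_\lambda$ is a $\Psi$-idempotent. We define
$$ \bZ_\lambda:=\bar e_\lambda\bZ_n. $$
This is a retract of $\bZ_n$, so it is compact. The construction is an analog, for the finite complex $Z^n$, of the splittings of $BV$ in \cite{MP,HarrisKuhn}.

\begin{lem}\label{lem:matrix}
If $e$ is an idempotent $k\times k$ matrix over $\FF_p[\GL_n]$, then
$$ \bar e\big(\bZ_n^{\vee k}\big)\simeq\bigvee_\lambda\bZ_\lambda^{\vee\dim e(\lambda^k)}. $$
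\end{lem}

\begin{proof}
The projective right module $e\,\FF_p[\GL_n]^k$ is a sum of modules $e_\lambda\FF_p[\GL_n]$. Tensoring with $\lambda$ shows that the number of copies is $\dim e(\lambda^k)$. Let $e'$ be the diagonal matrix with that many entries $e_\lambda$ for each $\lambda$. The isomorphism of projective modules gives matrices $u=eue'$ and $v=e've$ with $uv=e$ and $vu=e'$. By Proposition~\ref{prop:theta}(1), these identities hold for the barred maps after applying $\Psi^K$. Now use Lemma~\ref{lem:tel}(2) with $h=\bar v$.
\end{proof}

In particular, $\bZ_\lambda$ does not depend on the choice of $e_\lambda$. Taking $e=1$ gives the splitting $\bZ_n\simeq\bigvee_\lambda\bZ_\lambda^{\vee\dim\lambda}$ of the introduction.

\begin{thm}\label{thm:summand}
For every idempotent $e\in\FF_p[\GL_n]$,
$$ e(\HH\wedge B^n_+)\simeq\bigvee_{d\ge0}\bigvee_\lambda\big(\Sigma^{d\rho}\bZ_\lambda\big)^{\vee\dim e(\Gamma^d\otimes\lambda)}. $$
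\end{thm}

\begin{proof}
Write $e=\sum a_gg$ and $M=\bigvee M_d$. Consider the self-maps
$$ f=\Theta e\Theta^{-1},\qquad f'=\bigvee_df_d',\qquad f'_d=\sum_ga_g\,g\otimes\bar g $$
of $M$. Both $f$ and $f'$ are $\Psi$-idempotents. Fix $K$, and put $a=\Psi^K(f)$ and $a'=\Psi^K(f')$. By Proposition~\ref{prop:theta}(2), $a$ and $a'$ preserve a filtration which is finite in each degree, and they agree on its associated graded. Therefore
$$ u=a'a+(1-a')(1-a) $$
is the identity on the associated graded, and so is invertible. Since $ua=a'a=a'u$, the map $a'$ carries $\im a$ isomorphically onto $\im a'$. Lemma~\ref{lem:tel}(2), with $h=1$, gives
$$ e(\HH\wedge B^n_+)\simeq fM\simeq f'M=\bigvee_df'_dM_d. $$
Finally, $f'_d$ is the $d\rho$-fold suspension of the self-map associated to the idempotent matrix
$$ \sum_ga_g\,g\otimes g\in\mathrm{End}(\Gamma^d)\otimes\FF_p[\GL_n]. $$
This matrix acts on $\Gamma^d\otimes\lambda$ as $e$ does under the diagonal action. Lemma~\ref{lem:matrix} completes the proof.
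\end{proof}

\section{The dual Steenrod algebra}

The Steinberg module $\St=\FF_p[\GL_n]\epsilon_n$ is simple and projective, of dimension $p^{\binom n2}$. So for any finite-dimensional module $L$, the multiplicity of $\St$ in $L$ is $\dim\epsilon_nL$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:summand}, with $e=\epsilon_n$, to each term of Theorem~\ref{thm:Sankar}.
\end{proof}

The multiplicities are a matter of classical invariant theory. In the next statement, $\chi$ denotes a Brauer character, and the determinant is computed from the Brauer lifts of the eigenvalues of $g$ on $V$.

\begin{prop}\label{prop:mult}
For a simple $\FF_p[\GL_n]$-module $\lambda$,
$$ \sum_{d\ge0}m(\lambda,d)\,t^d=\frac1{|\GL_n|}\sum_{g\ p\text{-regular}}\frac{\chi_{\St}(g^{-1})\chi_\lambda(g)}{\det(1-tg)}=\frac{k_\lambda(t)}{\prod_{j=0}^{n-1}(1-t^{p^n-p^j})}, $$
where $k_\lambda(t)$ is a polynomial with nonnegative integer coefficients and $k_\lambda(1)=p^{\binom n2}\dim\lambda$.
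\end{prop}

\begin{proof}
The first equality is the orthogonality relation for the projective module $\St$. For the second, note that the series is the Hilbert series of $(S\otimes\lambda^*)\epsilon_n$. The invariant ring $\mathcal D=S^{\GL_n}$ is polynomial on generators of degrees $p^n-p^j$ \cite{Dickson}, and $S$ is a finitely generated free $\mathcal D$-module. So the graded summand $(S\otimes\lambda^*)\epsilon_n$ is also free over $\mathcal D$. Let $k_\lambda(t)$ count its generators by degree.

By the normal basis theorem, $S$ becomes the regular representation over the fraction field of $\mathcal D$. Hence $S\otimes\lambda^*$ becomes $\dim\lambda$ copies of the regular representation, and $k_\lambda(1)=\dim\lambda\cdot\dim\St$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose first that $G$ is a $p$-group. Since $k_\lambda(1)>0$, every $\bZ_\lambda$ occurs in Theorem~\ref{thm:main}. So every summand of every $\bZ_n$ occurs in $\HH\wedge\HH$, up to suspension. By Lemma~\ref{lem:KS} there are no other indecomposable summands.

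In general, let $P$ be a Sylow $p$-subgroup of $G$. The composite of the transfer and the projection
$$ \HH\to\HH\wedge G/P_+\to\HH $$
is multiplication by the unit $[G:P]$. Therefore $\HH\wedge\HH$ is a retract of $G_+\wedge_P(\HH\wedge\HH)$. This is a wedge of compact modules by Theorem~\ref{thm:main} for $P$, and Lemma~\ref{lem:KS} applies.
\end{proof}

\begin{rmk}
Mapping the splitting of Theorem~\ref{thm:main} into $\HH$ expresses the $RO(G)$-graded Steenrod algebra as a product of shifted summands of the Bredon cohomology of the closed manifolds $Z^n$.
\end{rmk}

\begin{rmk}
Let $p=2$. The term $n=1$ is $\bigvee_d\Sigma^{1+d\rho}\HH\wedge Z_+$. For $n=2$ the simple modules are $\FF_2$ and $V$, with multiplicity series
$$ \frac{t}{(1-t)(1-t^3)}\qquad\text{and}\qquad\frac{1+t^2}{(1-t)(1-t^3)}. $$
If $G=C_2$, then $Z=S^\sigma$ is the sign sphere, and the corresponding modules $\bZ_\lambda$ are $\HH\vee\Sigma^{2\sigma}\HH$ and $\Sigma^\sigma\HH$. Write $s$ for the degree $1$ and $t$ for the degree $\rho$. The terms $n\le2$ together form a free module with generating function
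$$ \frac{(1+s)(1+st)}{(1-t)(1-t^3)}. $$
This counts the monomials $\tau_0^{i}\tau_1^{j}\xi_1^{k}\xi_2^{l}$, with $i,j\le1$, in the basis of Hu and Kriz \cite{HuKriz}.
\end{rmk}

\section{Large summands}

Until the final proof, $G=C_p\times C_p$. We will find large indecomposable summands of $\bZ_n$ by constructing filtrations that all of its self-maps must preserve.

Put $G^*=\Hom(G,\mu_p)$. By (\ref{eq:fixed}), the components of $(Z^n)^G$ are indexed by $(G^*)^n$. Let
$$ U_n=H^0((Z^n)^G)=U_1^{\otimes n} $$
be the space of $\FF_p$-valued functions on this set. It is dual to the degree zero part of $\Psi^G(\bZ_n)$, so a self-map $f$ of $\bZ_n$ induces a self-map $f^*$ of $U_n$.

Let $R$ be the quotient of $H^*(BG)$ by its nilradical. It is a polynomial ring on two generators, and $\alpha\mapsto\alpha^*y$ identifies $G^*$ with its linear forms. Let $\Lambda\subset R\otimes U_n$ be the $R$-algebra generated by the coordinate functions $s_j(\alpha_1,\dots,\alpha_n)=\alpha_j$.

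\begin{lem}\label{lem:lattice}
For every self-map $f$ of $\bZ_n$, the map $1\otimes f^*$ preserves $\Lambda$.
\end{lem}

\begin{proof}
Choose a point $x_\alpha$ in each component of $(Z^n)^G$. Restricting a Borel class $w\in H^*((Z^n)_{hG})$ to the subspaces $BG\times\{x_\alpha\}$ gives a function $\hat w\in R\otimes U_n$.

We claim that these functions form exactly $\Lambda$. The bundle $S(\rho)^n\to Z^n$ gives a map $(Z^n)_{hG}\to B\mu_p^n$, whose restriction to $Z^n$ is surjective on cohomology. By Leray--Hirsch, $H^*((Z^n)_{hG})$ is generated over $H^*(BG)$ by the image of $H^*(B\mu_p^n)$. The class $y_j$ gives the function $\pm s_j$. For odd $p$, the exterior generators restrict to nilpotent classes and give $0$. This proves the claim.

A Borel class is a map of $\HH$-modules $w:\bZ_n\to\Sigma^kF(EG_+,\HH)$, and $\hat w(\alpha)$ is the image of $[x_\alpha]\in\pi_0^G\bZ_n$. The group $\pi_0^G\bZ_n$ is spanned by the $[x_\beta]$ and by transfers from proper subgroups. Write
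$$ f[x_\alpha]=\sum_\beta a_{\alpha\beta}[x_\beta]+(\text{transfers}). $$
Transfers vanish in $\Psi^G$, so $(f^*\phi)(\alpha)=\sum_\beta a_{\alpha\beta}\phi(\beta)$. They also vanish in $H^*(BG)$, since restriction to a proper subgroup is surjective and has index divisible by $p$. Hence $(1\otimes f^*)\hat w=\widehat{w\circ f}$, which lies in $\Lambda$.
\end{proof}

For $0\ne\gamma\in G^*$, let $\Lambda_{(\gamma)}$ be the localization of $\Lambda$ at the prime ideal $(\gamma)$ of $R$. Define an increasing filtration of $U_n$ by
$$ F^k_\gamma=\{\phi\in U_n:\gamma^k\phi\in\Lambda_{(\gamma)}\}. $$
By Lemma~\ref{lem:lattice}, every $f^*$ preserves every $F^k_\gamma$.

\begin{lem}\label{lem:filt}
Let $u,v$ be a basis of the linear functions on $G^*$, with $u(\gamma)=0$. For $n=1$, the space $F^k_\gamma$ has basis $u^av^b$, with $0\le a,b<p$ and $b\le k$. The filtration of $U_n$ is the tensor power of this one.
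\end{lem}

\begin{proof}
After scaling $v$, we may write $\alpha=v(\alpha)\gamma+u(\alpha)\delta$ for a fixed $\delta\in G^*$. For $n=1$ we have $\Lambda=R[s]/\prod_\alpha(s-\alpha)$. A difference $\alpha-\alpha'$ is a unit of $R_{(\gamma)}$ when $u(\alpha)\ne u(\alpha')$. By the Chinese remainder theorem, $\Lambda_{(\gamma)}$ is the product of its restrictions to the $p$ fibers of $u$. On the fiber $u=j$, it has basis
$$ (s-j\delta)^b=\gamma^bv^b,\qquad0\le b<p. $$
So the functions $\gamma^bu^av^b$ form a basis of $\Lambda_{(\gamma)}$. For general $n$, their tensor products form a basis. The lemma follows, since the $u^av^b$ are a basis of $U_1$.
\end{proof}

\begin{prop}\label{prop:large}
The module $\bZ_n$ has an indecomposable summand $Y$ with $\dim\Psi^G(Y)>n(p-1)$.
\end{prop}

\begin{proof}
We work in the category of finite-dimensional vector spaces with a filtration $F_\gamma$ for each $\gamma$. The Krull--Schmidt theorem holds there. A wedge decomposition of $\bZ_n$ induces a direct sum decomposition of $U_n$ in this category. So it suffices to find an indecomposable summand of $U_n$ of dimension greater than $N:=n(p-1)$.

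Let $Q\subset U_1$ be the space of homogeneous polynomials of degree $p-1$. Let $Q'$ be spanned by the constant function, the indicator function of $0$, and the eigenspaces of the nontrivial characters of the scalars $\FF_p^\times$. In the basis of Lemma~\ref{lem:filt}, replace $u^{p-1}v^{p-1}$ by the indicator function $(1-u^{p-1})(1-v^{p-1})$. The new basis is still adapted to $F_\gamma$, and it is the union of a basis of $Q$ and a basis of $Q'$. Thus $U_1=Q\oplus Q'$, compatibly with every $F_\gamma$. It follows that $Q^{\otimes n}$ is a summand of $U_n$.

Now fix a basis $u,v$ of the linear functions, and let $\gamma_1,\gamma_2,\gamma_3$ span the kernels of $u$, $v$ and $u+v$. Write $Q^{\otimes n}=\bigoplus_{k=0}^NW_k$, graded by total degree in $v$. By Lemma~\ref{lem:filt}, inside $Q^{\otimes n}$ we have
$$ W_k=F^k_{\gamma_1}\cap F^{N-k}_{\gamma_2},\qquad F^0_{\gamma_3}=\FF_p\cdot\omega,\qquad\omega=\big((u+v)^{p-1}\big)^{\otimes n}. $$
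Decompose $Q^{\otimes n}$ into indecomposables. Each of them is the sum of its intersections with the $W_k$, and one of them contains the line $F^0_{\gamma_3}$. That one contains all $N+1$ homogeneous components of $\omega$. These are nonzero, because the binomial coefficients $\binom{p-1}{b}$ are prime to $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
On restriction to a subgroup, a cell becomes a wedge of at most $|G|$ cells. So we may assume that $G=C_p\times C_p$. If $M$ is a retract of a module with $k$ cells, then $\dim\Psi^G(M)\le k$.

Suppose that $\HH\wedge\HH\simeq\bigvee M_j$. By Corollary~\ref{cor:main}, some suspension $Y'$ of the module $Y$ of Proposition~\ref{prop:large} is a retract of this wedge. Since $Y'$ is compact, its identity map is a finite sum of maps, each of which factors through some $M_j$. Its endomorphism ring is local, so one of these maps is invertible. Then $Y'$ is a retract of that $M_j$, and
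$$ \dim\Psi^G(M_j)>n(p-1). $$
As $n$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
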